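\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Analytic time-periodic flows of the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two-dimensional Euler flows in a fixed domain in which all particles return to their initial positions at a common time. In a disk, every such flow is a rigid rotation. We prove that for an open and dense set of functions $\rho$, and every small $\eta>0$, the domain $\{r<1+\eta\rho(\theta)\}$ carries at least $c\eta^{-2}$ such flows which are not stationary. They are smooth, their vorticity has a single nondegenerate critical point, and they are real-analytic in the interior when $\rho$ is analytic. These time-periodic solutions are neither relative equilibria nor superpositions of rigidly moving vortices. They are non-stationary closed geodesics of the group of area-preserving diffeomorphisms.
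\end{abstract}

\section{Introduction}

An ideal incompressible fluid in a bounded, simply connected domain $M\subset\R^2$ is governed by
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\omega\ \text{ in }M,\qquad \psi=0\ \text{ on }\partial M .
\end{equation}
Drivas and Nualart \cite{DN} call a steady flow on a channel or annulus \emph{laminar} if all its streamlines are non-contractible loops. They prove that laminar flows have the symmetry of the domain, extending work of Hamel and Nadirashvili \cite{HN1,HN2}; see also \cite{GXX}. They also construct time-periodic solutions near shear flows, by placing radial vortices in regions where the fluid moves rigidly.

This leaves a basic question. Can a smooth fluid in a fixed vessel oscillate forever without the help of a symmetry, either of the vessel or of a piece of the flow? The question bears on the long time behavior of \eqref{euler}, whose end states are conjectured to be solutions with precompact orbits \cite{DE,Sh}. We show that the answer is yes, and that it is yes within a time-dependent analogue of the laminar class.

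\begin{defi}
A solution of \eqref{euler} is \emph{closed} if its flow map is the identity at some time $T>0$. Two solutions are \emph{equivalent} if they are related by $u(t,x)\mapsto\kappa u(\kappa(t-t_0),x)$ with $\kappa\ne0$.
\end{defi}

Since vorticity is transported, a closed flow is $T$-periodic in time, and all its particle paths are loops. Our main result is the following.

\begin{theorem}\label{main}
There is an open and dense set $\mathcal G\subset C^\infty(\T)$, containing $\cos3\theta$, with the following property. For $\rho\in\mathcal G$ there are $\eta_0,c>0$, locally uniform in $\rho$, such that for every $0<\eta<\eta_0$ the domain
\[
M_\eta=\{r<1+\eta\rho(\theta)\}
\]
carries at least $c\eta^{-2}$ inequivalent closed Euler flows that are not stationary. Each belongs to $C^\infty(\R\times\overline{M_\eta})$, and at every time its vorticity has exactly one critical point, a nondegenerate minimum. If $\rho$ is real-analytic, these flows are real-analytic in $\R\times M_\eta$.
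\end{theorem}

The time-periodic and quasiperiodic solutions of the unforced equations that we know of are of three kinds.
\begin{enumerate}
\item Traveling and rotating waves \cite{CCG,CL,LZ}. These require a domain with a continuous symmetry, and are steady in a moving frame.
\item Solutions obtained by gluing. These were introduced by Crouseilles and Faou \cite{CF} and developed in \cite{DN,EPT}. They are smooth, but they rely on open sets of rigid motion and are not analytic.
\item Vortex patches, constructed by KAM and Nash--Moser methods in the plane \cite{BHM,HHM} and in bounded domains \cite{HHR}. Their vorticity is discontinuous.
\end{enumerate}
The flows of Theorem \ref{main} are of none of these kinds. To our knowledge they are the first analytic time-periodic Euler flows in a fixed planar domain that are not relative equilibria, and the first such smooth flows whose vorticity is nowhere locally constant.

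Let us explain the mechanism. In a time-periodic flow, the rotation frequency of a particle usually varies from one vorticity contour to the next. Resonances with the time frequency then occur on a dense set of contours, and they obstruct smoothness. A closed flow avoids this by giving all particles the same period. Moreover, the condition that the flow map be the identity is a Fredholm equation for the initial vorticity, with no small divisors.

To find non-stationary solutions of this equation we use the wall. The flow of constant vorticity in $M_\eta$ is nearly a rigid rotation, but it has a shear of size $\eta^2$. A vorticity gradient of size $\eta^2$ cancels the shear. That gradient supports Rossby waves, whose frequency is also of size $\eta^2$. The flow can close if the fluid makes a whole number $q\sim\eta^{-2}$ of revolutions during one period of a wave. We show that the wave frequency changes with the amplitude, so the amplitude can be tuned to achieve this for a whole range of $q$.

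By Arnold's principle \cite{Ar}, Euler flows are geodesics of the group $\mathcal D_\mu(M)$ of area-preserving diffeomorphisms. Steady flows whose particles share one period, called isochronal, give closed geodesics that are one-parameter subgroups; see \cite{DE,DMSY}. Theorem \ref{main} gives closed geodesics of a different type.

\begin{cor}
There is a nonempty $C^\infty$-open set of strictly convex domains $M$ for which $\mathcal D_\mu(M)$ has a smooth closed geodesic through the identity that is not a one-parameter subgroup. This set contains analytic domains with no symmetry at all.
\end{cor}

The perturbation of the wall is necessary. The following is a time-dependent counterpart of the rigidity theorem in \cite{DN}.

\begin{theorem}\label{rigid}
Every closed $C^2$ Euler flow in a disk is a rigid rotation.
\end{theorem}

We borrow several ideas. Ebin and Marsden \cite{EM} showed that the Lagrangian equations are a smooth ODE in a Sobolev space. The Fredholm property of the resulting exponential map is due to Ebin, Misio{\l}ek and Preston \cite{EMP}, and to \cite{BMP} for surfaces with boundary; we prove the case we need. Closing all trajectories in order to remove resonances goes back to Lortz \cite{Lo} for steady flows in three dimensions; see \cite{DEG,GLT} for recent developments. We also use an unfolding parameter as in Schmidt's proof of the Lyapunov center theorem \cite{Sc}, and Angenent's parameter trick \cite{An}.

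The paper is organized as follows. Section \ref{sec:key} writes the Euler equations in $M_\eta$ as a small perturbation of a Rossby wave equation in the disk, and defines the closing map. Section \ref{sec:waves} constructs nondegenerate closed waves of the limiting equation for generic $\rho$. Section \ref{sec:proof} continues them to Euler flows and proves their regularity. Section \ref{sec:rigid} proves Theorem \ref{rigid}.

\section{Key properties of closed flows near the disk}\label{sec:key}

Let $\D$ be the unit disk, $s=|x|^2/2$, and $R_t$ the rotation by the angle $t$. The area form is $ds\wedge d\theta$, and
\[
\{f,g\}=\nabla^\perp f\cdot\nabla g=f_sg_\theta-f_\theta g_s .
\]
We write $\bar f$ for the mean over $\theta$, and a prime for the $s$-derivative of a radial function. The operator $\Delta^{-1}$ has Dirichlet boundary conditions, $H^n=H^n(\D)$, and integrals are over $\D$ unless otherwise indicated.

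\subsection{A normal form for the flow of constant vorticity}
Since \eqref{euler} is invariant under dilations, we rescale $M_\eta$ to have area $\pi$. Let $\psi_\eta$ solve $\Delta\psi_\eta=2$ in $M_\eta$, with $\psi_\eta$ constant on $\partial M_\eta$ and $\psi_\eta(0)=0$. For $\rho=\sum_j\hat\rho_je^{ij\theta}$ set
\[
h_\rho(s)=-2\sum_{j\ge1}j|\hat\rho_j|^2(2s)^{j-1},\qquad b_\rho=-\Delta h_\rho .
\]
Using $\Delta r^{2n}=4n^2r^{2n-2}$, we find
\begin{equation}\label{bprime}
b_\rho'(s)=16\sum_{j\ge3}j(j-1)^2(j-2)|\hat\rho_j|^2(2s)^{j-3}.
\end{equation}

\begin{lemma}\label{normal}
For small $\eta$ there is an area-preserving diffeomorphism $Y_\eta:\overline\D\to\overline{M_\eta}$ such that, for each $n$,
\[
\|Y_\eta-\id\|_{C^n}\le C_n\eta,\qquad \|\psi_\eta\circ Y_\eta-s-\eta^2h_\rho\|_{C^n}\le C_n\eta^3 .
\]
Each $C_n$ is locally uniform in $\rho$. If $\rho$ is analytic, then $Y_\eta$ and $\psi_\eta\circ Y_\eta$ are analytic on $\overline\D$.
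\end{lemma}

\begin{proof}
Let $E$ be the harmonic extension of $\rho(\theta)(\cos\theta,\sin\theta)$. A dilate of $x+\eta E(x)$ maps $\overline\D$ diffeomorphically onto $\overline{M_\eta}$. Moser's argument \cite{Mo}, which uses one Neumann problem and one flow tangent to $\partial\D$, corrects it to an area-preserving map. This map is smooth in $\eta$ and is the identity at $\eta=0$. The pullback of $\psi_\eta$ solves a Dirichlet problem whose coefficients are smooth in $\eta$. It therefore has an expansion $s+\eta p_1+\eta^2p_2+O(\eta^3)$, with each $p_i$ constant on $\partial\D$.

The function $\chi_i=\frac1{2\pi}\int_0^{2\pi}t\,(p_i-\bar p_i)\circ R_t\,dt$ vanishes on $\partial\D$ and satisfies $\{\chi_i,s\}=\bar p_i-p_i$. Composing with the time-$\eta^i$ flow of $\nabla^\perp\chi_i$ replaces $p_i$ by $\bar p_i$ and changes otherwise only terms of higher order. We do this for $i=1$, and then for $i=2$ with the updated $p_2$. The result is a map $Y_\eta$ for which $p_1$ and $p_2$ are radial. All these operations preserve analyticity, and for each $n$ they involve finitely many derivatives of $\rho$.

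It remains to identify $p_1$ and $p_2$. The function $\psi_\eta-s$ is harmonic and vanishes at the origin. On compact subsets of $\D$ it equals $-\eta H+O(\eta^2)$, where $H=\sum_{j\ne0}\hat\rho_jr^{|j|}e^{ij\theta}$. Let $F$ be smooth and vanish near $[\frac12,\infty)$. By the mean value property,
\[
\int_{M_\eta}F(\psi_\eta)=\int F(s)+\frac{\eta^2}2\int F''(s)H^2+O(\eta^3).
\]
The left side also equals $\int F(s+\eta p_1+\eta^2p_2)+O(\eta^3)$. Hence $p_1=0$ and $p_2=-\frac12(\overline{H^2})'=h_\rho$.
\end{proof}

\subsection{The equations in a rotating frame}
Let $q\ge1$ be an integer. We look for an Euler flow with initial vorticity $2+q^{-1}\zeta\circ Y_\eta^{-1}$, and we write its flow map as
\begin{equation}\label{frame}
Y_\eta\circ R_t\circ X(\tau)\circ Y_\eta^{-1},\qquad \tau=t/q .
\end{equation}
The maps $Y_\eta\circ R_t$ preserve area, so they carry stream functions to stream functions. Thus \eqref{euler} is equivalent to
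\begin{equation}\label{model}
\begin{gathered}
\partial_\tau X=(\nabla^\perp k+v)\circ X,\qquad X(0)=\id,\\
\dv v=0,\qquad \curl(gv)=\zeta\circ X^{-1},\qquad v\cdot x|_{\partial\D}=0,
\end{gathered}
\end{equation}
where
\begin{equation}\label{gk}
g(\tau)=D(Y_\eta\circ R_{q\tau})^TD(Y_\eta\circ R_{q\tau}),\qquad k(\tau)=q\,(\psi_\eta\circ Y_\eta\circ R_{q\tau}-s).
\end{equation}
If $X(2\pi)=\id$, then the Euler flow is closed, with $T=2\pi q$.

When $\lambda=q\eta^2$ stays bounded, Lemma \ref{normal} gives
\begin{equation}\label{close}
\sup_\tau\big(\|g(\tau)-I\|_{C^8}+\|k(\tau)-\lambda h_\rho\|_{C^8}\big)\le C\eta .
\end{equation}
The coefficients oscillate rapidly in $\tau$, but we will not need bounds on their $\tau$-derivatives.

For $g=I$ and $k=\lambda h(s)$, with $b=-\Delta h$, the function $\zeta(\tau)=\zeta\circ X(\tau)^{-1}$ solves the \emph{Rossby system}
\begin{equation}\label{rossby}
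\partial_\tau\zeta+\{\Psi,\zeta\}=0,\qquad \Psi=\Delta^{-1}(\zeta-\lambda b).
\end{equation}
This system is autonomous and invariant under rotations. Integration by parts shows that it conserves $\int|\nabla\Psi|^2$ and $\int s\,\zeta$. It has the rest state $\zeta=\lambda b$, for which $X\equiv\id$.

\subsection{The closing map}
Fix a polynomial $h(s)$ and a number $\lambda_0>0$. We consider \eqref{model} for any smooth $g$ and $k$ such that $k(\tau)$ is constant on $\partial\D$ and $(g,k)$ is close to $(I,\lambda_0h)$ in the norm of \eqref{close}. We extend $g-I$ and $k-\lambda_0h$ outside $\overline\D$ by a fixed linear extension operator.

\begin{lemma}\label{ode}
For such $(g,k)$, and for $\zeta$ in a small ball $\mathcal U\subset H^4$ around $\lambda_0b$, system \eqref{model} has a unique solution $X\in C^1([0,2\pi];H^5)$ near the identity. It consists of area-preserving diffeomorphisms of $\overline\D$. The map $\zeta\mapsto X$ is smooth, and it depends continuously on $(g,k)$ in the $C^1(\mathcal U)$ norm. For $(g,k)=(I,\lambda h)$ it is also smooth in $\lambda$.
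\end{lemma}

\begin{proof}
For $X$ near $\id$ in $H^5$, let $\dv_X$ and $\curl_X$ be the divergence and curl computed with $DV(DX)^{-1}$ in place of $DV$. Consider the linear map
\[
(V,c)\mapsto\big(\dv_XV-c,\ \curl_X(g(\tau,X)V),\ X\cdot V|_{\partial\D}\big)
\]
from $H^5\times\R$ to $H^4\times H^4\times H^{9/2}(\partial\D)$. For $X=\id$ and $g=I$ it is an isomorphism, by the Dirichlet and Neumann problems. Since $H^4$ is an algebra, it depends smoothly on $X$ and remains invertible nearby. Let $\mathcal V(\tau,X)\zeta$ be the first component of the preimage of $(0,\zeta,0)$. We solve
\begin{equation}\label{ODE}
\partial_\tau X=(\nabla^\perp k)(\tau,X)+\mathcal V(\tau,X)\zeta
\end{equation}
as an ODE in $H^5$. Its right side and first derivative in $(X,\zeta)$ are Lipschitz in $(X,\zeta,g,k)$, uniformly in $\tau$, when $g$ and $k$ are measured in $C^8$. At the rest state the solution is $X\equiv\id$. Existence on $[0,2\pi]$ and the stated dependence now follow from ODE theory and Gr\"onwall's inequality.

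On $\partial\D$ we have $X\cdot V=0$, and $\nabla^\perp k$ is tangent to the unit circle. So the condition $|X|=1$ persists on $\partial\D$. Being $C^1$-close to the identity, $X$ is a diffeomorphism of $\overline\D$. The field $v=V\circ X^{-1}$ is tangent to $\partial\D$ and has constant divergence $c$. Hence $c=0$, the map $X$ preserves area, and \eqref{model} holds. Conversely, a solution of \eqref{model} near the identity solves \eqref{ODE}.
\end{proof}

Equation \eqref{ODE} is invariant under relabeling. If $(X,\zeta)$ solves it, then so does $(X\circ\Lambda,\zeta\circ\Lambda)$, for every smooth diffeomorphism $\Lambda$ of $\overline\D$ near the identity.

Let $w$ be an analytic function on $\overline\D$ vanishing on $\partial\D$, to be chosen in Section \ref{sec:waves}. Let $\Phi_\mu$ be the time-$\mu$ flow of $\nabla^\perp w$. We define the \emph{closing map}
\[
\F(\zeta,\mu)=\curl\big(X(2\pi)-\Phi_\mu\big)\in H^4 .
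\]
The parameter $\mu$ compensates for the freedom to translate a closed flow in time. A conservation law will force it to vanish.

\begin{lemma}\label{closing}
If the neighborhoods above and $|\mu|$ are small enough, then $\F(\zeta,\mu)=0$ if and only if $X(2\pi)=\Phi_\mu$.
\end{lemma}

\begin{proof}
Let $\xi=X(2\pi)-\Phi_\mu$, and let $\varepsilon$ bound the $H^5$ distance from both maps to the identity. Both maps have Jacobian one, so $\|\dv\xi\|_{H^4}\le C\varepsilon\|\xi\|_{H^5}$. Both preserve the circle, so $(X(2\pi)+\Phi_\mu)\cdot\xi=0$ there, and $\|x\cdot\xi\|_{H^{9/2}(\partial\D)}\le C\varepsilon\|\xi\|_{H^5}$. If $\curl\xi=0$, the div-curl estimate gives $\|\xi\|_{H^5}\le C\varepsilon\|\xi\|_{H^5}$. Thus $\xi=0$.
\end{proof}

\section{Closed Rossby waves in the disk}\label{sec:waves}

In this section $b(s)$ is a polynomial with $b'>0$ on $[0,\frac12]$. We write $\F_\lambda$ for the closing map of \eqref{rossby}.

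\subsection{Admissible profiles}
For $m\ge1$, let $\gamma_{m,1}<\gamma_{m,2}<\cdots$ be the Dirichlet eigenvalues of
\[
-\Delta\Psi=\gamma\,b'\Psi
\]
among functions $\Psi=f(r)e^{im\theta}$. They are simple for fixed $m$, and $\gamma_{m,1}$ is strictly increasing in $m$. Put $\gamma=\gamma_{2,1}$, and let $\varphi(r)e^{2i\theta}$ be a corresponding eigenfunction with $\varphi$ real. It is analytic on $\overline\D$. We set
\[
\lambda_0=\gamma/2,\qquad L=-\Delta-\gamma b',\qquad \phi_1=\varphi\cos2\theta,\qquad w=\varphi\sin2\theta .
\]
Let $P=\frac14(\varphi^2)'$. Let $Q=Q(r)\cos4\theta$ be the solution of $LQ=\frac\gamma4b''\varphi^2\cos4\theta$ that vanishes on $\partial\D$. It exists and is unique because $\gamma<\gamma_{4,1}$. Define the \emph{twist}
\begin{equation}\label{twist}
\mathcal T=2\int P\Big(LP-\frac\gamma4b''\varphi^2\Big)-\gamma\int\Big(b''\phi_1^2(P+Q)+\frac16b'''\phi_1^4\Big).
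\end{equation}

\begin{defi}
The profile $b$ is \emph{admissible} if $\mathcal T\ne0$ and
\begin{equation}\label{NR}
m\gamma\ne2n\gamma_{m,l}\qquad\text{for all }m,l,n\ge1\text{ with }(m,l,n)\ne(2,1,1).
\end{equation}
\end{defi}

Admissibility depends only on $b'$, and is unchanged if $b'$ is multiplied by a positive constant.

\begin{lemma}\label{generic}
The trigonometric polynomials $\rho$ for which $\hat\rho_3\neq0$ and $b_\rho$ is admissible are dense in $C^\infty(\T)$. They include $\cos3\theta$.
\end{lemma}

\begin{proof}
We first treat $b'=1$, which by \eqref{bprime} corresponds to $\rho=\cos3\theta$. Here $\gamma_{m,l}=j_{m,l}^2$, where $j_{m,l}$ is the $l$-th positive zero of the Bessel function $J_m$. For $m=1,2,3,4$, the values of $j_{m,1}^2/m$ to two decimals are
\[
14.68,\qquad 13.19,\qquad 13.57,\qquad 14.40 .
\]
For $m\ge5$, the bound $j_{m,1}>m+1.855\,m^{1/3}$ of \cite{QW} gives $j_{m,1}^2/m>13.3$. Hence $\gamma_{m,l}/m>\gamma/2$ unless $(m,l)=(2,1)$, and \eqref{NR} holds.

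In this case $\mathcal T=2\int(|\nabla P|^2-\gamma P^2)$. The function $P$ is radial, vanishes on $\partial\D$, and has integral zero. A minimizer of $\int|\nabla f|^2/\int f^2$ among such functions solves $-\Delta f=\kappa^2f+\text{const}$. It is therefore a multiple of $J_0(\kappa r)-J_0(\kappa)$. The integral of this function is
\[
\pi\big(2J_1(\kappa)/\kappa-J_0(\kappa)\big)=\pi J_2(\kappa).
\]
So the minimum equals $j_{2,1}^2=\gamma$, and nonzero minimizers do not vanish at the origin. But $P\not\equiv0$, and $P(0)=0$ because $\varphi=O(s)$. Thus $\mathcal T>0$.

Now let $\rho$ be any trigonometric polynomial with $\hat\rho_3\ne0$. By \eqref{bprime}, $b_\rho'$ is a positive multiple of $1+\sigma p(s)$. Here $\sigma=|\hat\rho_3|^{-2}$, and $p\ge0$ is a polynomial that does not depend on $\hat\rho_3$. Simple eigenvalues and their eigenfunctions depend analytically on parameters, and $L$ is invertible on the fourth angular mode. Hence $\mathcal T$ and each $m\gamma-2n\gamma_{m,l}$ in \eqref{NR} are analytic functions of $\sigma\in[0,\infty)$. None of them vanishes at $\sigma=0$. So all but countably many $\s\sigma$ are admissible, and an arbitrarily small change of $|\hat\rho_3|$ gives an admissible profile.
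\end{proof}

\subsection{Bifurcation from rest}
We fix the angular position of the wave by restricting to
\[
\mathcal S=\Big\{\zeta\in H^4:\int\zeta w=0\Big\}.
\]

\begin{proposition}\label{wave}
Let $b$ be admissible. Arbitrarily close to $(\lambda_0,\lambda_0b)$ there is $(\lambda_*,\zeta_*)\in\R\times\mathcal S$ with the following properties.
\begin{enumerate}
\item $\F_{\lambda_*}(\zeta_*,0)=0$, and the solution of \eqref{rossby} with datum $\zeta_*$ is $\zeta_*\circ R_{-\tau/2}$.
\item $\int\zeta_*\phi_1\ne0$.
\item The derivative of $\F_{\lambda_*}:\mathcal S\times\R\to H^4$ at $(\zeta_*,0)$ is invertible.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the linearization.} Perturb the rest state by $f\in H^4$. The variation of $X$ is $\nabla^\perp\chi$, with $\chi=0$ on $\partial\D$. The variation of $\zeta\circ X^{-1}$ is $f-\{\chi,\lambda b\}=f+\lambda b'\chi_\theta$. The background velocity vanishes, so
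\[
\partial_\tau\Delta\chi=f+\lambda\K\Delta\chi,\qquad \chi(0)=0,\qquad\text{where }\K=b'\,\partial_\theta\Delta^{-1}.
\]
Consequently
\[
D\F_\lambda(\lambda b,0)(f,\mu)=\mathcal L_\lambda f-\mu\Delta w,\qquad \mathcal L_\lambda=\int_0^{2\pi}e^{\tau\lambda\K}\,d\tau .
\]
The operator $\K$ is compact on $H^4$. Separating angular modes shows that its nonzero eigenvalues are $\pm im/\gamma_{m,l}$. Put
\[
e_1=-\tfrac12\Delta\phi_1=\tfrac\gamma2b'\phi_1,\qquad e_2=-\tfrac12\Delta w=\tfrac\gamma2b'w .
\]
Then $\lambda_0\K e_1=e_2$ and $\lambda_0\K e_2=-e_1$. The space $H^4$ is the direct sum of the $\K$-invariant subspaces
\[
N=\operatorname{span}(e_1,e_2),\qquad N^\perp=\Big\{f:\int f\phi_1=\int fw=0\Big\}.
\]
By \eqref{NR}, the spectrum of $\lambda_0\K$ on $N^\perp$ avoids $i\mathbb Z\setminus\{0\}$, which is the zero set of $(e^{2\pi z}-1)/z$. Hence $\mathcal L_{\lambda_0}$ is invertible on $N^\perp$.

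Identify $N$ with $\mathbb C$ by $e_1=1$ and $e_2=i$. On $N$, the operator $\mathcal L_\lambda$ is multiplication by $(e^{2\pi i\lambda/\lambda_0}-1)/(i\lambda/\lambda_0)$. This number vanishes at $\lambda_0$, where its derivative is $2\pi/\lambda_0$.

\medskip
\textbf{Step 2: the branch.} Consider $(f,\mu,\lambda)\mapsto\F_\lambda(\lambda b+f,\mu)$ for $f\in\mathcal S=\R e_1\oplus N^\perp$. It vanishes when $(f,\mu)=0$. At $\lambda_0$, its derivative in $(f,\mu)$ has kernel $\R(e_1,0)$ and range $N^\perp\oplus\R e_2$. The vector $\partial_\lambda\mathcal L_{\lambda_0}e_1=(2\pi/\lambda_0)e_1$ is not in this range.

These are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR}. It shows that the zeros near $(0,0,\lambda_0)$ with $(f,\mu)\neq0$ form a smooth curve, parametrized by $a\ne0$ and smooth through $a=0$, with
\[
\zeta_a=\lambda(a)b+ae_1+f_a^\perp,\qquad f_a^\perp\in N^\perp,\qquad \|f_a^\perp\|_{H^4}+|\mu(a)|=O(a^2),\qquad\lambda(0)=\lambda_0 .
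\]
The curve is obtained by applying the implicit function theorem after division by $a$. So, for small $a\ne0$, the full derivative in $(\zeta,\mu,\lambda)$ is onto and its kernel is the tangent line to the curve. It follows that property (3) holds at $\zeta_a$ whenever $\frac{d\lambda}{da}\ne0$.

We claim that $\mu(a)=0$. By Lemma \ref{closing}, $X(2\pi)=\Phi_{\mu}$. Since $\{w,s\}=-2\phi_1$, conservation of $\int s\,\zeta$ gives
\[
0=\int(s\circ\Phi_\mu-s)\,\zeta_a=\mu\Big(-2a\int\phi_1e_1+O(a^2)\Big).
\]
As $\int\phi_1e_1>0$, the claim follows for small $a$. Property (2) holds because $\int\zeta_a\phi_1=a\int\phi_1e_1$.

\medskip
\textbf{Step 3: the solutions are rotating waves.} Fix a small $a>0$, and let $\zeta(\tau)$ solve \eqref{rossby} with datum $\zeta_a$. Every rotation of every $\zeta(\tau)$ is the datum of a closed solution, and is $H^4$-close to $\lambda_0b$.

The $N$-component of $\zeta(\tau)$ never vanishes. Otherwise Step 2 would give $\zeta(\tau)=\lambda b$, contradicting conservation of energy. Rotations preserve $N^\perp$ and act on $N$ by twice the angle. So there is a $C^1$ function $\vartheta(\tau)$, with $\vartheta(0)=0$, such that the $N$-component of $\zeta(\tau)\circ R_{\vartheta(\tau)}$ is a positive multiple of $e_1$. By Step 2, this function equals $\zeta_{\tilde a}$ for some $\tilde a>0$. Along the curve, the energy $\int|\nabla\Psi|^2$ is a smooth function of the form $Ca^2+O(a^3)$ with $C>0$. It is strictly increasing for small $a>0$, and so $\tilde a=a$.

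Thus $\zeta(\tau)=\zeta_a\circ R_{-\vartheta(\tau)}$. With $\Psi_a=\Delta^{-1}(\zeta_a-\lambda b)$, equation \eqref{rossby} becomes
\[
\dot\vartheta\,\partial_\theta\zeta_a=\{\Psi_a,\zeta_a\}.
\]
Hence $\dot\vartheta$ is a constant $c$, and periodicity of the $N$-component gives $2c\in\mathbb Z$. Dividing by $a$ and letting $a\to0$, we get $c\,\partial_\theta e_1\to-\lambda_0\K e_1=-e_2$. Since $\partial_\theta e_1=-2e_2$, we conclude that $c=\frac12$ for small $a$. This proves property (1).

Set $\phi=-2\Psi_a$ and $\Gamma=2\lambda(a)$. We have shown that
\begin{equation}\label{steady}
\{s+\phi,\ \Gamma b-\Delta\phi\}=0,\qquad \phi|_{\partial\D}=0 .
\end{equation}
Moreover, $R_{-\tau/2}\circ X(\tau)$ is the flow of $-\frac12\nabla^\perp(s+\phi)$, and it is the identity at $\tau=4\pi$. The function $s+\phi$ is $C^2$-close to $s$. Its level curves are therefore nested loops, whose periods under $\nabla^\perp(s+\phi)$ are close to $2\pi$, and hence equal to $2\pi$. The period is the derivative of the enclosed area, and $s+\phi=\frac12$ on $\partial\D$. So $s+\phi$ and $s$ are equimeasurable:
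\begin{equation}\label{equi}
\int F(s+\phi)=\int F(s)\qquad\text{for every smooth }F .
\end{equation}

\medskip
\textbf{Step 4: the branch bends.} Expand
\[
\phi=a\phi_1+a^2\phi_2+a^3\phi_3+O(a^4)\ \text{ in }H^6,\qquad \Gamma=\gamma+a\Gamma_1+a^2\Gamma_2+O(a^3).
\]
The terms of order $a^2$ in \eqref{equi} give $\bar\phi_2=\frac12(\overline{\phi_1^2})'=P$.

By \eqref{steady}, the function $Z=-\Delta\phi+\Gamma b(s)-\Gamma b(s+\phi)$ satisfies $\{s+\phi,Z\}=0$. Since $L\phi_1=0$, it has an expansion $Z=a^2Z_2+a^3Z_3+O(a^4)$. The bracket relation gives
\[
\partial_\theta Z_2=0,\qquad \partial_\theta(Z_3-Z_2'\phi_1)=0 .
\]
Here $Z_2=L\phi_2-\Gamma_1b'\phi_1-\frac\gamma2b''\phi_1^2$. Integrating this radial function against $\phi_1$ shows that $\Gamma_1=0$. Its angular modes $0$ and $4$ then show that $Z_2=LP-\frac\gamma4b''\varphi^2$, and that the fourth mode of $\phi_2$ is $Q$. Next,
\[
Z_3=L\phi_3-\Gamma_2b'\phi_1-\gamma b''\phi_1\phi_2-\tfrac\gamma6b'''\phi_1^3 .
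\]
We integrate against $\phi_1$. Since $\varphi^2$ vanishes at $s=0$ and at $s=\frac12$,
\[
\int Z_3\phi_1=\int Z_2'\phi_1^2=-2\int Z_2P .
\]
Only the modes $0$ and $4$ of $\phi_2$ contribute to $\int b''\phi_1^2\phi_2$. Comparing with \eqref{twist}, we obtain
\[
\Gamma_2\int b'\phi_1^2=\mathcal T\neq0 .
\]
Therefore $\frac{d\lambda}{da}\ne0$ for all small $a>0$. For any such $a$, we may take $(\lambda_*,\zeta_*)=(\lambda(a),\zeta_a)$.
\end{proof}

\section{Time-periodic flows in curved domains: Proof of Theorem \ref{main}}\label{sec:proof}

Let $\rho_*$ be one of the trigonometric polynomials in Lemma \ref{generic}. We prove the conclusion of the theorem, with uniform constants, for all $\rho$ in a neighborhood of $\rho_*$. The union of these neighborhoods is the set $\mathcal G$.

Take $h=h_{\rho_*}$ and $b=b_{\rho_*}$. Fix $(\lambda_*,\zeta_*)$ as in Proposition \ref{wave}, so close to the rest state that three things hold:
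\begin{itemize}
\item Lemmas \ref{ode} and \ref{closing} apply near it;
\item its flow $X_*(\tau)$ moves every point by less than $1/10$;
\item $\zeta_*$ has exactly one critical point in $\overline\D$, an interior nondegenerate minimum.
\end{itemize}
The last requirement can be met because $b'>0$ and $H^4\subset C^2$.

\subsection*{Step 1: existence}
Let $\delta>0$ be small. Suppose that
\begin{equation}\label{range}
\|h_\rho-h\|_{C^8}<\delta,\qquad |q\eta^2-\lambda_*|<\delta,
\end{equation}
and that $\eta$ is small in terms of $\delta$. By \eqref{close} and Lemma \ref{ode}, the closing map $\F$ for the coefficients \eqref{gk} is $C^1$-close to $\F_{\lambda_*}$ near $(\zeta_*,0)$. By Proposition \ref{wave}(3) and the inverse function theorem, $\F$ has a zero $(\zeta,\mu)\in\mathcal S\times\R$ at which its derivative is invertible. This zero tends to $(\zeta_*,0)$ as $\delta\to0$. By Lemma \ref{closing}, $X(2\pi)=\Phi_\mu$.

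We now show that $\mu=0$. Let $G_\eta$ be the Dirichlet inverse Laplacian of $M_\eta$, pulled back by $Y_\eta$. The Euler flow \eqref{frame} conserves kinetic energy and total vorticity. At $t=2\pi q$ we have $R_t=\id$. Hence
\[
\mathcal E(\zeta\circ\Phi_\mu^{-1})=\mathcal E(\zeta),\qquad\text{where }\ \mathcal E(f)=\int f\,\psi_\eta\circ Y_\eta+\frac1{2q}\int f\,G_\eta f .
\]
For $\nu$ between $0$ and $\mu$, put $f_\nu=\zeta\circ\Phi_\nu^{-1}$. Then
\[
\frac d{d\nu}\mathcal E(f_\nu)=\int f_\nu\,\{w,\ \psi_\eta\circ Y_\eta+q^{-1}G_\eta f_\nu\}.
\]
For small $\delta$ and $\eta$, this is close to $\int\zeta_*\{w,s\}=-2\int\zeta_*\phi_1\ne0$. So $\mathcal E(f_\nu)$ is strictly monotone in $\nu$, and $\mu=0$. We have obtained a closed Euler flow with $T=2\pi q$.

\subsection*{Step 2: qualitative properties}
In the chart $Y_\eta$, the vorticity at time $t$ is
\[
2+q^{-1}\,\zeta\circ X(t/q)^{-1}\circ R_{-t}.
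\]
It has exactly one critical point, a nondegenerate minimum, because $\zeta$ is $C^2$-close to $\zeta_*$. The integral of $\zeta\circ X(t/q)^{-1}\circ R_{-t}$ against $\phi_1$ is close to $\int\zeta_*\phi_1$ at $t=0$, and close to $-\int\zeta_*\phi_1$ at $t=\pi/2$. Thus the flow is not stationary.

We claim that $T$ is the least positive time at which the flow map is the identity. Such times form a group. If the claim failed, one of them would lie in $[T/3,2T/3]$. Then $X(\tau)$ would be a rotation for some $\tau\in[2\pi/3,4\pi/3]$. Its angle would be less than $\pi/6$ in absolute value, since $X$ is close to $X_*$. On the other hand, $\zeta\circ X(\tau)^{-1}$ is close to $\zeta_*\circ R_{-\tau/2}$, with $\tau/2\in[\pi/3,2\pi/3]$. For small $\delta$, comparing the $N$-components gives a contradiction.

During one least period, a boundary particle goes around $\partial M_\eta$ exactly $q$ times. So different values of $q$ give inequivalent flows. For small $\eta$, at least $\delta\eta^{-2}$ integers $q$ satisfy \eqref{range}.

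\subsection*{Step 3: interior and tangential regularity}
From now on $\rho$, $\eta$ and $q$ are fixed. For small $\sigma=(\sigma_0,\tilde\sigma)\in\R\times\R^2$, the map
\[
\Lambda_\sigma(x)=R_{\sigma_0}x+(1-|x|^2)\tilde\sigma
\]
is a diffeomorphism of $\overline\D$. For $f\in H^4$ near $\zeta$, let $X_{\sigma,f}$ solve \eqref{ODE} with $f$ in place of $\zeta$ and with initial value $\Lambda_\sigma$. Consider the smooth map
\[
(f,\mu,\sigma)\mapsto\Big(\curl\big(X_{\sigma,f}(2\pi)-\Lambda_\sigma-\Phi_\mu\big),\ \int f\,(w\circ\Lambda_\sigma)\det D\Lambda_\sigma\Big)\in H^4\times\R .
\]
At $\sigma=0$ it equals $(\F(f,\mu),\int fw)$. By Step 1, its derivative in $(f,\mu)$ at $(\zeta,0,0)$ is invertible. By invariance under relabeling, it vanishes at $(\zeta\circ\Lambda_\sigma,0,\sigma)$, and $\sigma\mapsto\zeta\circ\Lambda_\sigma$ is continuous in $H^4$.

The implicit function theorem now shows that $\sigma\mapsto\zeta\circ\Lambda_\sigma\in H^4$ is smooth. The coefficients of \eqref{ODE} are smooth and $2\pi$-periodic in $\tau$, so
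\begin{equation}\label{trick}
(\tau,\sigma)\mapsto X(\tau)\circ\Lambda_\sigma\in H^5
\end{equation}
is smooth for all $\tau\in\R$. Evaluating at an interior point and varying $\tilde\sigma$, we see that $X$ is smooth in $\R\times\D$. Varying $\sigma_0$, we see that all derivatives of $X$ in $(\tau,\theta)$ are bounded up to $\partial\D$.

If $\rho$ is analytic, then $g$ and $k$ continue analytically to a neighborhood of $\R\times\overline\D$. We may use this continuation in the argument just given. Indeed, $X$ takes values in $\overline\D$, so neither the relabeled solutions nor the derivative at $(\zeta,0,0)$ depend on the extension. All the maps between Banach spaces above are then analytic, and so is \eqref{trick}. Hence $X$ is analytic in $\R\times\D$, and the velocity is analytic in $\R\times M_\eta$.

\subsection*{Step 4: regularity up to the boundary}
Let $z(t,\cdot)=Y_\eta\circ R_t\circ X(t/q)$ be the particle position, regarded as a complex number. Let $\omega_0=2+\zeta/q$ be the vorticity as a function of the label $(s,\theta)$. We work in the collar $\frac14\le s<\frac12$, where $|z_\theta|$ is bounded below.

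Incompressibility means that
\begin{equation}\label{zs}
z_s=\big(\beta-i|z_\theta|^{-2}\big)z_\theta
\end{equation}
for a real function $\beta$. Transport of vorticity is Cauchy's formula $\operatorname{Re}(z_{ts}\bar z_\theta-z_{t\theta}\bar z_s)=\omega_0$, where in this step the bar denotes complex conjugation. By \eqref{zs}, it reads
\begin{equation}\label{beta}
\beta_t=|z_\theta|^{-2}\big(\omega_0-2\operatorname{Im}(z_{t\theta}/z_\theta)\big).
\end{equation}
Since $z(0)=z(T)=Y_\eta$, the function $\beta(0)=\beta(T)$ is smooth up to the boundary. Integrating \eqref{beta} over a period gives
\begin{equation}\label{omega}
\omega_0=2\int_0^T|z_\theta|^{-2}\operatorname{Im}(z_{t\theta}/z_\theta)\,dt\ \Big/\int_0^T|z_\theta|^{-2}\,dt .
\end{equation}
Let $\mathcal C_j$ be the class of smooth functions of $t\in[0,T]$ and of the label in the collar, all of whose derivatives of order at most $j$ in $s$, and of any order in $(t,\theta)$, are bounded. By Step 3, $z\in\mathcal C_0$. If $z\in\mathcal C_j$, then \eqref{omega}, \eqref{beta} and \eqref{zs} show in turn that $\omega_0$, $\beta$ and $z_s$ belong to $\mathcal C_j$. Thus $z\in\mathcal C_{j+1}$. By induction, $z$ is smooth up to the boundary, and so is the velocity. This completes the proof of Theorem \ref{main}. \qed

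\section{Rigidity in the disk: Proof of Theorem \ref{rigid}}\label{sec:rigid}

The proof integrates a Riccati-type identity along trajectories, in the spirit of Hopf \cite{Ho}.

\begin{proof}[Proof of Theorem \ref{rigid}]
We may assume $M=\D$. Let $\Xi_t$ be the flow map, with $\Xi_T=\id$. Fix a unit vector $e$ and write
\[
D\Xi_t(x)\,e=\exp(\ell)\,(\cos\alpha,\sin\alpha),
\]
with $\ell$ and $\alpha$ continuous in $(t,x)$. The increment of $\alpha$ over $[0,T]$ lies in $2\pi\mathbb Z$. By continuity, it does not depend on $x$ or $e$. Denote it by $\Omega T$.

The vector $D\Xi_te$ solves the linear equation with matrix $\nabla u\circ\Xi_t$. In the positive orthonormal frame whose first vector is $(\cos\alpha,\sin\alpha)$, this matrix is
\[
\begin{pmatrix}\dot\ell&\dot\alpha-\omega_0\\ \dot\alpha&-\dot\ell\end{pmatrix},
\]
where $\omega_0$ is the initial vorticity. Therefore
\[
\det\nabla u\circ\Xi_t=-\dot\ell^2-\dot\alpha^2+\omega_0\dot\alpha .
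\]
Let $\Gamma_0=\int\omega_0$ be the circulation. Since $u$ is tangent to the unit circle, Stokes' theorem and the Cauchy--Schwarz inequality give
\[
\int\det\nabla u=\frac12\oint_{\partial\D}(u_1\,du_2-u_2\,du_1)=\frac12\int_0^{2\pi}|u|^2\,d\theta\ge\frac{\Gamma_0^2}{4\pi}.
\]
We integrate the determinant identity over $\D$ and average over $[0,T]$. The time average of $\dot\alpha$ is $\Omega$, so
\[
\frac1T\int_0^T\!\!\int\big(\dot\ell^2+(\dot\alpha-\Omega)^2\big)\le\Omega\Gamma_0-\pi\Omega^2-\frac{\Gamma_0^2}{4\pi}=-\frac{(\Gamma_0-2\pi\Omega)^2}{4\pi}.
\]
Hence $\dot\ell=0$ and $\dot\alpha=\Omega$ everywhere. As $e$ was arbitrary, $D\Xi_t=R_{\Omega t}$. Since $\Xi_t$ preserves the disk, $\Xi_t=R_{\Omega t}$.
\end{proof}

We end with two comments on the scope of the results.

\begin{remark}[Ellipses]
By \eqref{bprime}, the gradient $b_\rho'$ vanishes identically exactly when $\rho$ contains only the modes $|j|\le2$. These are the infinitesimal deformations of the disk into ellipses, where the flow of constant vorticity is isochronal and supports no Rossby waves. We do not know whether an ellipse other than a disk carries a non-stationary closed flow.
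\end{remark}

\begin{remark}[Several frequencies]
The construction is limited to domains near the disk and to one time frequency. With two independent frequencies the particle paths cannot all close, and small divisors return. Whether the quasiperiodic solutions of \cite{CF,DN} have analytic counterparts is not settled here.
\end{remark}

\end{document}
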